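\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathrm T}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
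\newcommand{\fz}{\mathfrak z}
\newcommand{\roots}{\mathfrak R}
\newcommand{\CE}{\mathcal E}
\newcommand{\CL}{\mathcal L}
\newcommand{\CS}{\mathcal S}
\newcommand{\RR}{\operatorname{RR}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\even}{\mathrm{even}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{$[Q,R]=0$ for proper cocompact actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quantization and invariant multiplicities}
Let $(M,J)$ be an almost complex manifold, and let $G$ be a Lie group acting properly on $M$ and preserving $J$. The group may be noncompact or non-unimodular, and it may have infinitely many components. We assume that the action is \emph{cocompact}, i.e.\ that $M/G$ is compact.

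For an equivariant vector bundle $\CE$, restrict the Dolbeault--Dirac operator to invariant forms:
\[
D_\CE:\Omega^{0,\even}(M,\CE)^G\longrightarrow\Omega^{0,\odd}(M,\CE)^G .
\]
This operator is Fredholm \cite{MZ}, and we denote its index by $\dim Q(M,\CE)^G$. For compact $G$, this integer is the multiplicity of the trivial representation in the equivariant index. For unimodular $G$, Bunke's appendix to \cite{MZ} identifies it with the integer that Hochs and Landsman \cite{HL} obtain from the assembly map.

We use the following notation.
\begin{itemize}
\item $\g$ is the Lie algebra of $G$, $\fr$ is its radical, and $\fs=\g/\fr$. We view $\fs^*$ as a subspace of $\g^*$.
\item For $X\in\g$, we set $X_M(x)=\frac{d}{dt}e^{tX}x|_{t=0}$.
\item $G_x$ is the stabilizer of $x$, a compact group, and $\g_x$ is its Lie algebra.
\end{itemize}
Recall that $\fs$ is compact exactly when the identity component of $G$ is amenable.

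\subsection{Quantization of symplectic manifolds}
Let $\CL$ be an equivariant Hermitian line bundle with an invariant Hermitian connection of curvature $-i\Omega$. We call $\CL$ \emph{positive} if $\Omega(v,Jv)>0$ for all $v\ne0$. The moment map $\mu:M\to\g^*$ is defined by $i\la\mu,X\ra=L_X+\nabla_{X_M}$, where $L_X$ is the action of $X$ on sections. It is equivariant, and
\begin{equation}\label{moment}
d\la\mu,X\ra=\Omega(X_M,\cdot),\qquad \Omega(X_M,Y_M)=\la\mu,[X,Y]\ra .
\end{equation}
Set $M_\xi=\mu^{-1}(\xi)/G_\xi$. If $0$ is a regular value, then $M_0$ is a compact symplectic orbifold, possibly empty, and we write $\RR(M_0,\CL^k)$ for its Riemann--Roch number. If $0$ is a singular value, then $\RR(M_0,\CL^k)$ denotes the index localized at $\mu^{-1}(0)$ (Definition \ref{defRR}), as in Paradan's work on compact groups \cite{P1}. It depends only on a neighborhood of $\mu^{-1}(0)$.

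The main theorem of Szenes and Vergne \cite{SV} concerns a compact connected group whose maximal torus has isolated fixed points. It says that $k\mapsto\dim Q(M,\CL^k)^G$ is quasi-polynomial for $k\ge1$, and zero if $0\notin\mu(M)$. The range $k\geq 1$ is the point of that theorem. For general $G$, what has been available is the theorem of Mathai and Zhang \cite{MZ}, which requires $k$ to be large and $0$ to be a regular value. Our first result removes both restrictions.

\begin{theorem}\label{first}
Let the Lie group $G$ act properly and cocompactly on $(M,J)$, and let $\CL$ be a positive equivariant line bundle. Assume either that $\fs$ is compact, or that $0\in\mu(M)$. Then
\begin{itemize}
\item $\dim Q(M,\CL^k)^G=\RR(M_0,\CL^k)$ for every $k\ge1$;
\item this function is quasi-polynomial for $k\geq1$, and any integer $d\ge1$ such that $G_x$ acts trivially on $\CL_x^d$ for all $x\in\mu^{-1}(0)$ is a period;
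\item it is identically zero if $0\notin\mu(M)$.
\end{itemize}
\end{theorem}

The assumption cannot be dropped.

\begin{example}\label{disc}
Let $M$ be the hyperbolic plane, let $G$ be the $m$-fold cover of $\mathrm{PSL}(2,\R)$, and let $\CL$ be the equivariant $m$th root of the canonical bundle. Then $\CL$ is positive, and $\mu(M)$ is one sheet of a hyperboloid, so $M_0=\emptyset$. The stabilizer of a point is a circle. It acts with weight $k$ on the fiber of $\CL^k$, and with weight $k-m$ on the fiber of $\wedge^{0,1}\TT^*M\otimes\CL^k$. Hence, for $k\ge1$,
\[
\dim Q(M,\CL^k)^G=\begin{cases}-1,&\text{if }k=m,\\ \phantom{-}0,&\text{otherwise.}\end{cases}
\]
\end{example}

We now describe what happens for an arbitrary group. An element $\lambda\in\fs^*$ is \emph{strongly elliptic} if its stabilizer in $\mathrm{Int}(\fs)$ is compact. Such a $\lambda$ lies in $\ft^*$ for a compact Cartan subalgebra $\ft\subset\fs$. Choose positive roots $\roots^+=\roots_c^+\cup\roots_n^+$, compact and noncompact, for which $\lambda$ is dominant, and let $\rho=\rho_c+\rho_n$ be the corresponding half-sums. These choices are unique up to conjugation by the stabilizer of $\lambda$. The tangent space $\TT_\lambda(G\lambda)$ has an invariant complex structure compatible with its symplectic form. Its weights are the $\alpha\in\roots_c^+$ with $(\alpha,\lambda)>0$, together with the elements of $-\roots_n^+$.

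\begin{definition}\label{defexc}
A strongly elliptic $\lambda\in\fs^*$ is \emph{exceptional} if
\[
\lambda=w\rho-\rho_c+\rho_n
\]
for some $w$ in the Weyl group of $\fs_\C$. In this case we set $\sgn(\lambda)=(-1)^{|\roots_n^+|}\det(w)$. There is then a unique line in $\wedge^\bullet_\C\TT^*_\lambda(G\lambda)$ on which $\fs_\lambda$ acts by $i\lambda$ (Lemma \ref{kostant}). We denote by $\chi_\lambda$ the character of $G_\lambda$ on this line.
\end{definition}

There are finitely many exceptional coadjoint orbits, and they depend only on $G$. If $\fs$ is compact, the only one is $\{0\}$. If $\lambda/k$ is a regular value of $\mu$, then $\CL^k\otimes\chi_\lambda^{-1}$ descends to the orbifold $M_{\lambda/k}$ and has a Riemann--Roch number there. At singular values, this number is again defined by localization (\S\ref{sec:proof}).

\begin{theorem}\label{main}
Let any Lie group $G$ act properly and cocompactly on $(M,J)$, and let $\CL$ be a positive equivariant line bundle. Then, for every $k\ge1$,
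\begin{equation}\label{formula}
\dim Q(M,\CL^k)^G=\sum_{G\lambda\ \mathrm{exceptional}}\sgn(\lambda)\,
\RR\bigl(M_{\lambda/k},\,\CL^k\otimes\chi_\lambda^{-1}\bigr).
\end{equation}
If $\fs$ is not compact, then $0\notin\mu(M)$, and $k\mu(M)$ meets an exceptional orbit for only finitely many $k$.
\end{theorem}

Landsman \cite{La} and Hochs--Landsman \cite[Conjecture 1.1]{HL} conjectured that $\dim Q(M,\CL)^G=\RR(M_0,\CL)$ whenever $G$ is unimodular and $0$ is a regular value of $\mu$. Example \ref{disc} with $m=1$ disproves this, and Theorem \ref{main} gives the correct formula.

\begin{corollary}\label{HLcor}
The Hochs--Landsman conjecture holds if the identity component of $G$ is amenable, and it holds for every $G$ if $M_0\neq\emptyset$. For a connected semisimple group with finite center, it fails for some $M$ if and only if $G$ is noncompact and has a compact Cartan subgroup.
\end{corollary}

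\subsection{The ideas of the proof}
For compact $G$, one deforms the Dirac operator by the Hamiltonian vector field of $\|\mu\|^2$ and shows that the zeros outside $\mu^{-1}(0)$ do not contribute. In general $\g$ has no invariant norm, and the available vector fields are not Hamiltonian. This is the obstacle noted in \cite[Remark 3.3]{MZ}. We proceed in three steps.

First, we prove a vanishing criterion for the vector field of an \emph{arbitrary} equivariant map $\phi:M\to\g$ (Proposition \ref{criterion}). An identity for trace norms makes the derivative of $\phi$ drop out of the estimate, so that only weights remain.

Second, we localize in stages along the derived series of $\fr$, and then along $\fs$ if $\fs$ is compact. At each stage, the positivity of $\CL$ gives the required inequality between weights (Proposition \ref{stage}).

Third, a maximum principle shows that $\mu(M)\cap\fs^*$ consists of strongly elliptic elements (Proposition \ref{elliptic}). A cross-section then replaces $G$ by a subgroup with amenable identity component. The exceptional orbits come from Kostant's theorem, applied to the normal bundle of this cross-section.

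\subsection{Comments on $[Q,R]=0$ and noncompact groups}
For compact $G$ and $M$, the conjecture of Guillemin and Sternberg \cite{GS} was proved by Meinrenken \cite{Me} and, at singular values, by Meinrenken and Sjamaar \cite{MS}. Other proofs are due to Tian and Zhang \cite{TZ} and to Paradan \cite{P1}. Loizides \cite{Lo} derived the singular case from \cite{SV}. Paradan and Vergne \cite{PV} weakened the positivity hypothesis, and Ma and Zhang \cite{MaZ} treated noncompact $M$ with proper moment map. In all of these works $G$ is compact.

Hochs and Landsman proved their conjecture for groups with a cocompact discrete normal subgroup. Mathai and Zhang \cite{MZ} proved it when $\g$ has an invariant inner product, and for all $G$ after replacing $\CL$ by a large power. Hochs and Mathai \cite{HM} extended the result for large powers to actions that are not cocompact.

For semisimple $G$, Hochs \cite{Ho} computed multiplicities of discrete series under the assumption that $\mu(M)$ is strongly elliptic. This assumption is known to hold when $\mu$ is proper; see \cite{We,P2}. Proposition \ref{elliptic} shows that it follows from cocompactness. The closest antecedent of \eqref{formula} is due to Hochs and Song \cite{HS}. For reductive $G$, under spin hypotheses, they express the invariant index of a $\mathrm{Spin}^c$ Dirac operator through multiplicities for a maximal compact subgroup $K$ and the spinor module of $\g/\fk$. Example \ref{disc} is in the spirit of their formula, but we have not seen its consequence for the conjecture of \cite{HL} recorded.

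Several of our tools are borrowed. The deformation and the scheme of the local estimate come from \cite{TZ}. For compact groups, vanishing criteria in terms of weights are found in \cite{P1,PV}. Equivariant families of inner products are used as in \cite{HM}. The localized index is a variant of the one in \cite{HM,Br}, which we construct directly because $G$ need not be unimodular. Lemma \ref{weights} adapts the key geometric proposition of \cite{SV}, and the cross-section is modeled on \cite{We}. For noncompact $G$, we do not compare the localized index at a singular value with the Riemann--Roch number of a desingularization.

\subsection{Contents of the paper}
We construct the localized index in \S\ref{sec:index} and prove the vanishing criterion in \S\ref{sec:van}. The amenable case is treated in \S\ref{sec:amen} and the general case in \S\ref{sec:general}. In \S\ref{sec:regular} we identify the localized index at a regular value. The notation is collected in \S\ref{sec:not}.

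\section{The localized index}\label{sec:index}

In \S\S\ref{sec:index}--\ref{sec:amen} and \S\ref{sec:regular}, the action is proper but need not be cocompact. Subsets, functions, metrics, connections and sections are invariant unless stated otherwise. A closed subset is \emph{cocompact} if its image in $M/G$ is compact. By \cite{Pal}, invariant metrics and partitions of unity exist. Moreover, every $x\in M$ has arbitrarily small \emph{tubes}: neighborhoods $G\times_{G_x}S$, where the slice $S$ is a ball centered at $x$ in a representation of $G_x$.

\subsection{The deformed operator}
Choose a Hermitian metric on $M$ and a smooth non-invariant function $f\ge0$. We require that $f$ vanish identically on no orbit, and that its support meet each cocompact set in a compact set. For a function $u$ with such a support, put $u^\flat(x)=\int_Gu(gx)\,dg$, using a left Haar measure. All functions $u^\flat$ transform under $G$ by the same character. Fubini's theorem gives $\int_Muh=\int_Mf\,(u^\flat/f^\flat)\,h$ for invariant $h$ with cocompact support. Hence $\vartheta=d\log f^\flat$ is an invariant $1$-form, and
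\begin{equation}\label{parts}
\int_Mf\,\dv v=-\int_Mf\,\vartheta(v)
\end{equation}
for every invariant vector field $v$ with cocompact support.

Let $\CE$ be a $\Z_2$-graded Hermitian bundle, and set $\CS=\wedge_\C^\bullet\TT M\otimes\CE$. This is the bundle of $\CE$-valued $(0,\bullet)$-forms. Clifford multiplication is $c(v)=\epsilon(v)-\epsilon(v)^*$, where $\epsilon$ is exterior multiplication. We give invariant sections the norm $\|s\|^2=\int_Mf|s|^2$. Fix a Hermitian Clifford connection $\nabla$, and let $D$ be any symmetric operator on invariant sections of the form
\[
D=\sum_jc(e_j)\nabla_{e_j}+(\text{odd endomorphism}).
\]
By \eqref{parts}, the endomorphism $c(\vartheta)/2$ is one possible choice. Elliptic regularity and Rellich's lemma apply to invariant sections supported in a given cocompact set. For such sections and any $\delta>0$, the Lichnerowicz formula gives
\begin{equation}\label{garding}
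\|Ds\|^2\ge(1-\delta)\|\nabla s\|^2-C_\delta\|s\|^2 .
\end{equation}

An equivariant map $\phi:M\to\g$ defines the invariant vector field $\kappa(x)=\phi(x)_M(x)$. For $\tau>0$, set $D_\tau=D+i\tau c(\kappa)$. Define the endomorphism $m(X)$ of $\CS$ by $i\,m(X)=L_X+\nabla_{X_M}$. If $X\in\g_x$, then $i\,m(X)$ is the action of $X$ on $\CS_x$. On invariant sections we have $\nabla_\kappa=i\,m(\phi)$. Expanding the square therefore gives
\begin{equation}\label{bochner}
D_\tau^2=D^2+\tau^2|\kappa|^2+\tau R,
\end{equation}
where $R$ is a Hermitian endomorphism. At a zero $x$ of $\kappa$,
\begin{equation}\label{Rx}
R(x)=i\sum_jc(e_j)c(\nabla_{e_j}\kappa)+2m(\phi(x)).
\end{equation}

\subsection{Localization}
Let $Z$ be a cocompact set which is open and closed in the zero set of $\kappa$.

\begin{definition}
A \emph{model} at $Z$ is a family $P_\tau$ of odd first-order differential operators on a proper $G$-manifold $M'$, essentially self-adjoint on invariant sections with cocompact support, with two properties.
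\begin{itemize}
\item[(a)] A neighborhood of $Z$ in $M$ is identified with an open subset of $M'$. There the bundles and norms agree, and $P_\tau=D_\tau$.
\item[(b)] For each neighborhood $U$ of $Z$, the infimum of $\|P_\tau s\|/\|s\|$ over sections $s$ vanishing on $U$ tends to infinity with $\tau$.
\end{itemize}
\end{definition}

By the index of an odd operator we mean the index of its part from even to odd sections.

\begin{lemma}\label{models}
Models exist. For large $\tau$, the operator $P_\tau$ is Fredholm, and its index depends neither on $\tau$ nor on the model.
\end{lemma}

\begin{proof}
Choose $\zeta:M\to[0,1]$, equal to $1$ near $Z$, whose support is cocompact and contains no other zero of $\kappa$. On $M'=\{\zeta>0\}$, set
\begin{equation}\label{standard}
P_\tau=\zeta D\zeta+i\tau c(\kappa).
\end{equation}
Cut-off functions of $n^{-1}\log\zeta$ exhaust $M'$, and their commutators with $P_\tau$ are $O(1/n)$. So $P_\tau$ is essentially self-adjoint. By \eqref{bochner}, we have $P_\tau^2\ge\tau^2|\kappa|^2+\tau\zeta^2R$, and $R$ is bounded on $M'$. This gives (b).

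Now take two models $P_\tau$ and $P'_\tau$. Choose functions with $\theta_1^2+\theta_2^2=1$, where $\theta_1$ equals $1$ near $Z$ and has cocompact support in the common open set. By (b), for both models
\[
\|P_\tau s\|^2\ge\tfrac12\|P_\tau\theta_2s\|^2-C\|s\|^2\ge a_\tau^2\|\theta_2s\|^2-C\|s\|^2 ,
\]
with $a_\tau\to\infty$. Multiplication by $\theta_1$ is compact on the domain of $P_\tau$, so both operators are Fredholm for large $\tau$. The index of \eqref{standard} is then constant, since $c(\kappa)$ is bounded.

To compare the indices, we use the argument of the relative index theorem (cf.\ \cite{Bu}). Reverse the grading of the second model, and put
\[
\mathcal P=\begin{pmatrix}P_\tau&a_\tau\theta_1\\ a_\tau\theta_1&-P'_\tau\end{pmatrix}.
\]
Its index is the difference of the two indices. The off-diagonal entries of $\mathcal P^2$ are $\pm a_\tau c(d\theta_1)$. Hence $\mathcal P^2\ge a_\tau^2-C'(a_\tau+1)$, and $\mathcal P$ is invertible for large $\tau$.
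\end{proof}

We denote this common index by $\Ind(\CE,\phi,Z)$.

\begin{proposition}\label{props}
\begin{enumerate}
\item $\Ind(\CE,\phi,Z)$ is additive in $Z$ and in $\CE$. It vanishes if $\CE^\even\cong\CE^\odd$ near $Z$.
\item It is independent of the metrics, of $\nabla$, of $f$ and of the choice of $D$. It does not change when $J$ is deformed near $Z$.
\item Let $U$ be open with cocompact closure, and let $\phi_t$ be a homotopy whose vector fields $\kappa_t$ do not vanish on $\partial U$. Then $\Ind(\CE,\phi_t,U\cap\{\kappa_t=0\})$ is constant.
\item If $M/G$ is compact, then $\Ind(\CE,\phi,\{\kappa=0\})=\dim Q(M,\CE)^G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Use the model \eqref{standard}. By Lemma \ref{models}, only the germ of the data along $Z$ matters. We may thus assume that a deformation as in (2) is supported where $\zeta=1$. It then gives a continuous family of Fredholm operators, and (2) follows. For (1), take functions $\zeta$ with small disjoint supports, and use direct sum connections. For (3), take $\zeta=1$ on $\overline U$, such that no $\kappa_t$ vanishes on $\operatorname{supp}\zeta\setminus U$. For (4), take $\zeta=1$.
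\end{proof}

\section{A vanishing criterion}\label{sec:van}

Suppose $\beta\in\g_x$ acts on a complex representation $V$ of $G_x$. Write $\tr^+(\beta|V)$ for the sum of the positive eigenvalues of $-i\beta$ on $V$. We set
\[
e_x(\beta)=\tr^+(\beta|\TT_xM)-\tr^+(\beta|\g_\C),
\]
where $\TT_xM$ is a complex vector space via $J$. The function $e_x$ is Lipschitz on $\g_x$.

\begin{proposition}\label{criterion}
Let $\CL$ be a line bundle with moment map $\mu$, and let $\phi:M\to\g$ be any equivariant map. If
\begin{equation}\label{crit}
\la\mu(x),\phi(x)\ra+e_x(\phi(x))>0
\end{equation}
for every $x\in Z$, then $\Ind(\CL,\phi,Z)=0$.
\end{proposition}

We begin with some linear algebra. Let $\|A\|_1=\tr(A^{\mathsf T}A)^{1/2}$ be the trace norm on the endomorphisms of a Euclidean space $V$.

\begin{lemma}\label{trace}
Let $B$ be a skew endomorphism of $V$ preserving a subspace $O$. Suppose that $A$ commutes with $B$, that $AO=0$, and that $(A-B)V\subset O$. Then
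\[
\|A\|_1-\|A-B\|_1=\|B\|_1-2\|B|_O\|_1 .
\]
\end{lemma}

\begin{proof}
All the data split over the eigenspaces of $B^2$, so we may assume $B^2=-b^2$ with $b\geq0$. The case $b=0$ is trivial. If $b>0$, then $B/b$ is orthogonal. In the decomposition $V=O^\perp\oplus O$, we have
\[
B^{-1}A=\begin{pmatrix}1&0\\N&0\end{pmatrix},\qquad 1-B^{-1}A=\begin{pmatrix}0&0\\-N&1\end{pmatrix}
\]
for some $N:O^\perp\to O$. The trace norms of these two matrices are $\tr(1+N^{\mathsf T}N)^{1/2}$ and $\tr(1+NN^{\mathsf T})^{1/2}$. Since $N^{\mathsf T}N$ and $NN^{\mathsf T}$ have the same nonzero eigenvalues, the difference is $\dim O^\perp-\dim O$. Multiplying by $b$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Fix $x\in Z$, and put $\beta=\phi(x)\in\g_x$. Let $B$ be the action of $\beta$ on $\TT_xM$, let $O$ be the tangent space to the orbit, and let $A=(\nabla\kappa)_x$. Since $\kappa$ is invariant, $A$ commutes with $G_x$, and $AO=0$. Moreover, $Av=Bv+(d\phi(v))_M(x)$. Thus Lemma \ref{trace} applies.

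We first bound $R(x)$. For a skew endomorphism $F$, the operator $\gamma(F)=\frac14\sum_jc(e_j)c(Fe_j)$ has norm $\frac14\|F\|_1$. Let $ib_j$ be the eigenvalues of $\beta$ on the complex space $\TT_xM$. Then $\beta$ acts on $\CS_x$ by $\gamma(B)+im_0$, where
\[
m_0=\la\mu(x),\beta\ra+\tfrac12\sum_jb_j .
\]
Taking Hermitian parts in \eqref{Rx}, we obtain
\[
R(x)=2i\gamma(A-A^{\mathsf T}-B)+2m_0\ \ge\ 2m_0-\tfrac12\|A-B\|_1-\tfrac12\|A\|_1 .
\]
We have $\|B\|_1=2\sum_j|b_j|$. Since $O\cong\g/\g_x$, we also have $\|B|_O\|_1\le2\tr^+(\beta|\g_\C)$. Lemma \ref{trace} now gives
\begin{equation}\label{pointwise}
\|A\|_1+R(x)\ge2m_0+\tfrac12\|B\|_1-\|B|_O\|_1\ge2\bigl(\la\mu(x),\beta\ra+e_x(\beta)\bigr)>0 .
\end{equation}

Next we recover the term $\|A\|_1$ from the rest of \eqref{bochner}. The polar decomposition provides a $G_x$-invariant endomorphism $\Lambda$ of $\TT_xM$, of norm at most $1$, with $\tr(\Lambda A)=\|A\|_1$. Extend it to an invariant field of endomorphisms of norm at most $1$ on a tube at $x$, and put $v=\Lambda\kappa$. For $s$ supported in this tube, expand the inequality $\int_M f\sum_j|\nabla_{e_j}s+\tau(v,e_j)s|^2\ge0$ and use \eqref{parts}. The result is
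\[
\|\nabla s\|^2+\tau^2\bigl\||\kappa|s\bigr\|^2\ge\tau\int_Mf\,(\dv v+\vartheta(v))\,|s|^2 .
\]
At $x$, the function $\dv v+\vartheta(v)$ equals $\|A\|_1$. Combine this with \eqref{bochner}, \eqref{pointwise}, and \eqref{garding} for small $\delta$. We find $a>0$ and a smaller tube on which
\[
\|D_\tau s\|^2\ge(a\tau-C)\|s\|^2 .
\]

Finally, cover $Z$ by finitely many such tubes, inside the region where the model \eqref{standard} equals $D_\tau$. Choose functions with $\sum_j\theta_j^2=1$, where $\theta_0$ vanishes near $Z$ and each other $\theta_j$ is supported in one of the tubes. Then $\|P_\tau s\|^2\ge\sum_j\|P_\tau\theta_js\|^2-C\|s\|^2$. By the estimate above and property (b), $P_\tau$ is invertible for large $\tau$.
\end{proof}

\section{Quasi-polynomial behavior of multiplicities: the amenable case}\label{sec:amen}

From now on, $\CL$ is positive.

\subsection{The index attached to an ideal}
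Choose an equivariant family of inner products $(\cdot,\cdot)_x$ on $\g$, i.e.\ an invariant metric on the bundle $M\times\g$. For a $G$-invariant ideal $\fb\subset\g$, put
\[
Z_\fb=\{x\in M;\ \mu(x)|_\fb=0\}.
\]
Let $\phi_\fb(x)\in\fb$ be the vector dual to $\mu(x)|_\fb$, and let $\kappa_\fb$ be the associated vector field.

\begin{lemma}\label{segment}
Let $y$ lie in a slice at $x$, and let $\beta\in\g_y$. Then
\[
\beta\in\g_x,\qquad\la\mu(y),\beta\ra=\la\mu(x),\beta\ra,\qquad e_y(\beta)=e_x(\beta).
\]
If $x\in Z_\fb$, then all zeros of $\kappa_\fb$ in the tube lie in $Z_\fb$, whatever the family of inner products.
\end{lemma}

\begin{proof}
The segment from $x$ to $y$ is fixed by $\beta$, and the weights of $\beta$ on $\CL$ and on $\TT M$ are constant along it. This proves the first statement. If $x\in Z_\fb$ and $\kappa_\fb(y)=0$, we apply it to $\beta=\phi_\fb(y)$. We get $|\phi_\fb(y)|_y^2=\la\mu(x),\beta\ra=0$.
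\end{proof}

\begin{definition}\label{defRR}
If $Z_\fb$ is cocompact, we set
\[
\RR_\fb(M,\CE)=\Ind(\CE,\phi_\fb,Z_\fb),\qquad \RR(M_0,\CE)=\RR_\g(M,\CE).
\]
\end{definition}

By Lemma \ref{segment} and Proposition \ref{props}(3), this number is well defined and independent of the inner products. In particular, it does not change if $\mu$ is replaced by $k\mu$. When $M/G$ is compact, the zero ideal gives $\RR_{\{0\}}(M,\CE)=\dim Q(M,\CE)^G$. We show in \S\ref{sec:regular} that $\RR(M_0,\CE)$ is the orbifold Riemann--Roch number when $0$ is a regular value.

\begin{proposition}\label{quasi}
Suppose that $\mu^{-1}(0)$ is cocompact. Then there is $d\ge1$ such that $G_x$ acts trivially on $\CL_x^d$ for all $x\in\mu^{-1}(0)$. For any such $d$, the function $k\mapsto\RR(M_0,\CL^k)$ is polynomial on each class of $\Z/d\Z$.
\end{proposition}

\begin{proof}
If $\mu(x)=0$, then the compact group $G_x$ acts on $\CL_x$ by a character of finite order. The corresponding power of $\CL$ has a nowhere vanishing invariant section on a tube at $x$. Cocompactness gives the existence of $d$.

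For any admissible $d$, the same argument gives invariant sections $s_1,\dots,s_n$ of $\CL^d$ with no common zero on $\mu^{-1}(0)$. Near this set, Clifford multiplication by $(s_1,\dots,s_n)$ identifies the even and odd parts of $\wedge^\bullet(\C^n\otimes\CL^d)$. By Proposition \ref{props}(1),
\[
\sum_{j=0}^n(-1)^j\binom nj\RR(M_0,\CL^{k+jd})=0\qquad\text{for all }k\in\Z.\qedhere
\]
\end{proof}

\subsection{Localization in stages}
Positivity enters through the following lemma.

\begin{lemma}\label{weights}
Let $\beta$ lie in the center of $\g_x$, and suppose that
\[
\la\mu(x),[X,[\beta,X]]\ra\ge0\qquad\text{for all }X\in[\beta,\g].
\]
Then $e_x(\beta)\ge0$.
\end{lemma}

\begin{proof}
For $a>0$, give $\g(a)=\ker((\ad\beta)^2+a^2)$ the complex structure $I=a^{-1}\ad\beta$. The map $X\mapsto X_M(x)-J(IX)_M(x)$ is complex linear. It sends $\g(a)$ into the $ia$-eigenspace of $\beta$ on $\TT_xM$, so it suffices to show that it is injective.

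Let $X$ be in the kernel, and put $v=(IX)_M(x)$. Then $X_M(x)=Jv$, and \eqref{moment} gives
\[
0\le\la\mu(x),[X,IX]\ra=\Omega(Jv,v)=-\Omega(v,Jv).
\]
Hence $v=0$. Thus $IX$ lies in $\g_x$ and commutes with $\beta$, which forces $X=0$.
\end{proof}

\begin{proposition}\label{stage}
Let $\fb\subset\fa$ be $G$-invariant ideals, with $\fb$ solvable and $Z_\fb$ cocompact. Assume either that $[\fa,\fa]\subset\fb$, or that $\fa=\g$ and $\g/\fb$ is compact semisimple. Then $\RR_\fb(M,\CL)=\RR_\fa(M,\CL)$.
\end{proposition}

\begin{proof}
In the second case, choose the inner products so that they induce minus the Killing form on $\g/\fb$. Write $\phi_\fa=\phi_\fb+\psi$, so that $\psi(x)$ is orthogonal to $\fb$. Let $\bar\psi(x)$ be the image of $\psi(x)$ in $\fa/\fb$. Put $\phi_t=\phi_\fb+t\psi$. For $t>0$, this is the map $\phi_\fa$ of a rescaled family of inner products. By Lemma \ref{segment}, the zeros of $\kappa_t$ in a tube at a point of $Z_\fa$ lie in $Z_\fa$.

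We claim that each $x\in Z_\fb\setminus Z_\fa$ has a tube in which every zero of every $\kappa_t$, $t>0$, satisfies \eqref{crit}.

Let $y$ be such a zero in the slice, and put $\beta=\phi_t(y)\in\g_x\cap\fa$. Let $\fv$ be the image of $\g_x\cap\fa$ in $\fa/\fb$. Then $\bar\psi(y)\in\fv$. If $\bar\psi(x)\notin\fv$, a small tube therefore contains no zeros. Otherwise, choose a $G_x$-equivariant linear section $j:\fv\to\g_x\cap\fa$, and put
\[
\beta'=\bigl(\beta-t\,j\bar\psi(y)\bigr)+t\,j\bar\psi(x).
\]
The first summand lies in $\g_x\cap\fb$. This is a solvable ideal of the compact Lie algebra $\g_x$, hence it is central. The second summand is fixed by $G_x$. So $\beta'$ is central in $\g_x$, and its image in $\fa/\fb$ is $t\bar\psi(x)$.

Let $X\in[\beta',\g]\subset\fa$, with image $\bar X\in\fa/\fb$. Since $\mu(x)$ vanishes on $\fb$, the number $\la\mu(x),[X,[\beta',X]]\ra$ equals $0$ in the first case, and $t|[\bar\psi(x),\bar X]|^2$ in the second. Lemma \ref{weights} gives $e_x(\beta')\ge0$. Now we use Lemma \ref{segment} and the Lipschitz property of $e_x$:
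\[
\la\mu(y),\beta\ra+e_y(\beta)\ \ge\ t\Bigl(|\psi(y)|_y^2-C\,|\bar\psi(y)-\bar\psi(x)|\Bigr).
\]
Here $C$ depends only on $x$. As $\psi(x)\ne0$, the right hand side is positive for $y$ near $x$. This proves the claim.

Choose a neighborhood $U$ of $Z_\fb$ with cocompact closure, covered by tubes of the two kinds above, such that $\kappa_0$ has no zeros in $\overline U\setminus Z_\fb$. For small $t$, the field $\kappa_t$ has no zeros on $\partial U$. For small $t>0$, its zeros in $U$ form a disjoint union $Z_\fa\sqcup Z'$ of two cocompact sets, and \eqref{crit} holds on $Z'$. Propositions \ref{props} and \ref{criterion} give
\[
\RR_\fb(M,\CL)=\Ind(\CL,\phi_t,Z_\fa)+\Ind(\CL,\phi_t,Z')=\RR_\fa(M,\CL).\qedhere
\]
\end{proof}

\begin{corollary}\label{stages}
Let $\fb$ be a solvable $G$-invariant ideal with $Z_\fb$ cocompact. Then $\RR_\fb(M,\CL)=\RR_\fr(M,\CL)$. If $\fs$ is compact, this number equals $\RR(M_0,\CL)$.
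\end{corollary}

\begin{proof}
Apply Proposition \ref{stage} to the successive ideals $\fb+\fr^{(j)}$, where $\fr^{(j)}$ is the derived series of $\fr$. If $\fs$ is compact, apply it once more to $\fr\subset\g$.
\end{proof}

Take $\fb=\{0\}$ and replace $\CL$ by $\CL^k$. Together with Proposition \ref{quasi}, this proves Theorem \ref{first} when $\fs$ is compact. The next section shows that $\fs$ is always compact when $0\in\mu(M)$.

\section{Arbitrary groups: the main result}\label{sec:general}

In this section $M/G$ is compact. We identify $\fs^*$ with $\fs$ by minus the Killing form.

\subsection{The image of the moment map}

\begin{lemma}\label{curve}
Let $x\in Z_\fr$, and let $\eta\in\fs^*$ vanish on $\g_x$. Then there is a smooth curve $x(t)$ in $Z_\fr$ with $x(0)=x$ and $\mu(x(t))=\mu(x)+t\eta+O(t^2)$.
\end{lemma}

\begin{proof}
Let $T\subset G_x$ be the closure of $\exp(\g_x\cap\fr)$. It is a torus acting trivially on $\fs$. Let $F$ be the component of its fixed point set through $x$. On $F$, the map $\mu|_\fr$ takes values in the space of $T$-fixed forms on $\fr$ that vanish on $\g_x\cap\fr$.

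By \eqref{moment}, the image of $d\mu_x$ is the annihilator of $\g_x$. Averaging over $T$ shows that $\mu|_\fr$ is a submersion at $x$ from $F$ to the space just described. It also shows that $\eta=d\mu_x(v)$ for some $v\in\TT_xF$. Thus $F\cap Z_\fr$ is smooth near $x$, and $v$ is tangent to it.
\end{proof}

\begin{proposition}\label{elliptic}
For every $x\in Z_\fr$, the element $\mu(x)\in\fs^*$ is strongly elliptic.
\end{proposition}

\begin{proof}
Write $\xi=\mu(x)=\xi_h+\xi_e+\xi_n$ for the decomposition into commuting hyperbolic, elliptic and nilpotent parts. Each part is fixed by $G_x$. Along a curve as in Lemma \ref{curve}, we write $\xi(t)=\mu(x(t))$.

\emph{The hyperbolic part vanishes.} Let $h(\xi)=\sum(\operatorname{Re}z)^2$, summed over the eigenvalues $z$ of $\ad\xi$. This function is continuous and invariant, so $h\circ\mu$ attains its maximum on $Z_\fr$ at some point $x$. The image of $\g_x$ in $\fs$ consists of elliptic elements commuting with $\xi_h$, so it is orthogonal to $\xi_h$. We may therefore take $\eta=\xi_h$ in Lemma \ref{curve}.

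Let $a$ be an eigenvalue of $\ad\xi_h$, of multiplicity $n_a$. Consider the $n_a$ eigenvalues of $\ad\xi(t)$ whose real parts are near $a$. Their sum is smooth in $t$, with real part $n_aa(1+t)+O(t^2)$. By the Cauchy--Schwarz inequality, $h(\xi(t))\ge(1+t)^2h(\xi)+O(t^2)$. So the maximum is $0$. Thus $\ad\mu(x)$ has imaginary spectrum for \emph{all} $x\in Z_\fr$.

\emph{The nilpotent part vanishes.} Let $x\in Z_\fr$ be arbitrary. Choose a Cartan decomposition $\fs=\fk\oplus\fp$ such that $\fk$ contains $\xi_e$ and the image of $\g_x$. The centralizer $\fz$ of $\xi_e$ is reductive and stable under the Cartan involution. Lemma \ref{curve} applies to every $\eta\in\fz\cap\fp$.

Take for $\eta$ the $\fp$-component of $\xi_n\in[\fz,\fz]$. Let $q(t)$ be the sum of the squares of the $\dim\fz$ eigenvalues of $\ad\xi(t)$ near $0$. The function $q$ is smooth and nonpositive, and $q(0)=0$. Hence
\[
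0=q'(0)=2\tr_\fz(\ad\xi_n\ad\eta)=2\tr_\fz\bigl((\ad\eta)^2\bigr).
\]
Since $\eta\in[\fz,\fz]\cap\fp$, this gives $\eta=0$. So the nilpotent element $\xi_n$ lies in $\fk$, and it is zero.

\emph{The centralizer is compact.} Now $\ad\xi$ is semisimple. Take any $\eta\in\fz\cap\fp$. The eigenvalues of $\ad\xi(t)$ are $z+ta+o(t)$, where $(z,a)$ runs over the joint eigenvalues of $\ad\xi$ and $\ad\eta$. The numbers $a$ are real, so they must all vanish. Thus $\eta=0$, and $\fz\subset\fk$.
\end{proof}

If $\fs$ is not compact, then $0$ is not strongly elliptic, and so $0\notin\mu(M)$. This completes the proof of Theorem \ref{first}. In this case the invariant function $(\mu,\mu)$ is positive on $Z_\fr$, hence bounded below there by a positive constant. This proves the last assertion of Theorem \ref{main}.

\subsection{The strongly elliptic set}
Let $\lambda$ be strongly elliptic, and choose $\ft$ and $\roots^+$ as in the introduction. We introduce the following objects.
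\begin{itemize}
\item $\fl\subset\fs$ is the compact subalgebra containing $\ft$ whose roots are generated by the compact simple roots, and $\fm$ is its orthogonal complement.
\item $\fu\subset\fs_\C$ is the sum of the positive root spaces not contained in $\fl_\C$.
\item $H\subset G$ is the stabilizer of the pair $(\fl,\fu)$.
\item $\fc\subset\fl^*$ is the open cone of those $\xi$ for which $-i\ad\xi$ is positive definite on $\fu$.
\end{itemize}
The Lie algebra $\fh$ of $H$ is the preimage of $\fl$ in $\g$, and $H$ acts on $\fs$ through a compact group.

No noncompact root is orthogonal to $\lambda$, so $\fs_\lambda\subset\fl$. The pair $(\fl,\fu)$ therefore depends only on $\lambda$. Conjugating into $\ft^*$ by $\exp\fl$, we see that $\fc$ is exactly the set of strongly elliptic elements with this pair. Hence $G\times_H\fc\to\fs^*$ is injective. It is also a local diffeomorphism, since $\fs_\xi\subset\fl$ for $\xi\in\fc$. The strongly elliptic set is thus a finite disjoint union of open sets $G\fc\cong G\times_H\fc$.

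Give $\fm$ the $H$-invariant complex structure whose weights are the compact roots of $\fu$ and the elements of $-\roots_n^+$. For $\xi\in\fc$, it is compatible with the form $\la\xi,[\cdot,\cdot]\ra$. This is checked on each root plane when $\xi\in\ft^*$, and follows in general by conjugation.

Let $W^1$ be the set of Weyl group elements $w$ for which $w\rho-\rho$ is $\fl$-dominant, and put $\lambda_w=w\rho-\rho+2\rho_n$. The compact simple reflections permute $\roots_n^+$, so $\rho_n$ is orthogonal to the roots of $\fl$. It follows that the exceptional elements of $\fc$ are the $H$-conjugates of those $\lambda_w$, $w\in W^1$, which lie in $\fc$.

\begin{lemma}\label{kostant}
For $\lambda=\lambda_w$, let $N_\lambda$ be the compact coadjoint orbit $H\cdot(-\lambda)$. There are positive $H$-equivariant line bundles $\CL_\lambda\to N_\lambda$, with moment map the inclusion, such that as virtual representations of $H$,
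\[
\wedge^\bullet_\C\fm=\sum_{H\lambda_w}(-1)^{|\roots_n^+|}\det(w)\,Q(N_{\lambda_w},\CL_{\lambda_w}).
\]
The sum runs over the distinct orbits $H\lambda_w$ with $w\in W^1$. If $\lambda=\lambda_w\in\fc$, then the line in Definition \ref{defexc} exists and is unique, and the fiber of $\CL_\lambda$ at $-\lambda$ is $\chi_\lambda^{-1}$.
\end{lemma}

\begin{proof}
Kostant's theorem \cite{Ko} states that $H^j(\fu,\C)$ is the direct sum of the irreducible $\fl$-modules with highest weights $w\rho-\rho$, where $w\in W^1$ has length $j$. It also states that $w\rho-\rho$ has multiplicity one in the exterior algebra of the dual of the sum of all positive root spaces.

Let $\fp^+\subset\fu$ be the sum of the noncompact positive root spaces. Up to a shift of parity by $|\roots_n^+|$, we have an $H$-isomorphism
\[
\wedge^\bullet_\C\fm^*\cong\det(\fp^+)\otimes\wedge^\bullet\fu^* .
\]
As a virtual $H$-module, the right hand side equals $\det(\fp^+)\otimes H^\bullet(\fu,\C)$. This is a multiplicity-free sum of $\fl$-modules with highest weights $\lambda_w$, and $H$ permutes the summands.

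Fix an $H$-orbit of summands. Their highest weight lines, for all choices of a Borel subalgebra of $\fl_\C$, form a positive line bundle over $H\lambda_w$. By the Borel--Weil--Bott theorem, the index of this bundle is the sum of these summands. Dualizing gives the formula.

Finally, let $\lambda=\lambda_w\in\fc$. Then $\TT_\lambda(G\lambda)=\fm\oplus\fl/\fs_\lambda$. The algebra $\fs_\lambda$ acts by $i\lambda$ on the highest weight line just described, which occurs in $\wedge^\bullet_\C\fm^*$. By the multiplicity one statement, $\wedge_\C^\bullet\TT_\lambda^*(G\lambda)$ contains no other line of weight $\lambda$.
\end{proof}

\subsection{Proof of the formula}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to prove \eqref{formula}. By Corollary \ref{stages},
\[
\dim Q(M,\CL^k)^G=\RR_\fr(M,\CL^k).
\]

\emph{The cross-section.} Let $\sigma_x:\fs\to\g$ be the linear section whose image is orthogonal to $\fr$ for $(\cdot,\cdot)_x$. Put $\bar\mu(x)=\mu(x)\circ\sigma_x$. The map $\bar\mu:M\to\fs^*$ is equivariant, and it equals $\mu$ on $Z_\fr$. By Proposition \ref{elliptic}, the finitely many disjoint open sets
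\[
\bar\mu^{-1}(G\fc)=G\times_HY,\qquad Y=\bar\mu^{-1}(\fc),
\]
cover $Z_\fr$. In particular, each $Y\cap Z_\fr$ is cocompact for $H$. We compute the contribution of one of these open sets to $\RR_\fr(M,\CL^k)$.

Along $Y$, we have $\TT M=\TT Y\oplus\fm$, where $X\in\fm$ corresponds to the vector $\sigma_y(X)_M(y)$. The derivative of $\sigma$ takes values in $\fr$. Hence, at $y\in Y\cap Z_\fr$,
\[
d\la\bar\mu,X\ra=\Omega(\sigma_y(X)_M,\cdot).
\]
So at these points $\TT Y$ and $\fm$ are $\Omega$-orthogonal, and $\Omega$ restricts to $\la\mu(y),[\cdot,\cdot]\ra$ on $\fm$.

Shrink $Y$ to a small neighborhood of $Y\cap Z_\fr$. Then $Y$ is symplectic, and $\CL|_Y$ is positive for some $H$-invariant almost complex structure. The sum of this structure and that of $\fm$ is tamed by $\Omega$, hence invariantly homotopic to $J$. By Proposition \ref{props}(2), we may assume that it equals $J$, and that $\TT Y$ and $\fm$ are orthogonal.

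Restriction to $Y$ identifies $G$-invariant sections of $\CS$ with $H$-invariant sections of $\wedge^\bullet_\C\TT Y\otimes\wedge^\bullet_\C\fm\otimes\CL^k$. The norms agree for a suitable weight $f$ on $Y$. Derivatives along $\fm$ act on invariant sections as endomorphisms, and $\phi_\fr$ takes values in $\fh$. Thus $D_\tau$ becomes the deformed Dirac operator of the $H$-manifold $Y$. The contribution of $G\times_HY$ is therefore
\begin{equation}\label{contrib}
\RR_\fr(Y,\CL^k\otimes\wedge^\bullet_\C\fm).
\end{equation}

\emph{The shift.} Let $\lambda=\lambda_w$, and let $D_N$ be the Dirac operator of $(N_\lambda,\CL_\lambda)$. The ideal $\fr$ acts trivially on $N_\lambda$ and on $\CL_\lambda$, so the vector field $\kappa_\fr$ of $Y\times N_\lambda$ is that of $Y$. Take $P_\tau$ as in \eqref{standard} on $Y$. Then $P_\tau\otimes1+1\otimes D_N$, with graded tensor products, is a model on $Y\times N_\lambda$. Its two terms anticommute, so its index is that of $P_\tau$ twisted by $\ker D_N$. By Lemma \ref{kostant}, the number \eqref{contrib} equals
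\[
\sum_{H\lambda_w}(-1)^{|\roots_n^+|}\det(w)\,\RR_\fr(Y\times N_{\lambda_w},\CL^k\boxtimes\CL_{\lambda_w}).
\]

\emph{The last localization.} The bundle $\CL^k\boxtimes\CL_\lambda$ is positive. The ideal $\fr$ is solvable, and the quotient of $\fh$ by its radical is compact. Corollary \ref{stages}, applied to $H$, gives
\begin{equation}\label{defshift}
\RR_\fr(Y\times N_\lambda,\CL^k\boxtimes\CL_\lambda)=\RR\bigl((Y\times N_\lambda)_0,\CL^k\boxtimes\CL_\lambda\bigr).
\end{equation}
The zero level of the moment map of $Y\times N_\lambda$ consists of the pairs $(y,-k\mu(y))$ with $y\in Y\cap Z_\fr$ and $k\mu(y)\in H\lambda$. It is empty unless $\lambda\in\fc$.

If $\lambda\in\fc$, then $\lambda$ is exceptional, and the reduced space is $M_{\lambda/k}$. We define $\RR(M_{\lambda/k},\CL^k\otimes\chi_\lambda^{-1})$ to be the right hand side of \eqref{defshift}. If $\lambda/k$ is a regular value of $\mu$, the stabilizers on this zero level are finite. Then $0$ is a regular value for $Y\times N_\lambda$, and Proposition \ref{regular} shows that our definition gives the orbifold Riemann--Roch number.

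Each exceptional orbit lies in exactly one of the sets $G\fc$, and it meets $\fc$ in a single $H$-orbit. Summing over the sets $G\fc$ gives \eqref{formula}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{HLcor}]
The first sentence follows from Theorem \ref{first}. Let $G$ be connected and semisimple with finite center. If $G$ is compact, Theorem \ref{first} applies. If $G$ has no compact Cartan subgroup, then there are no strongly elliptic elements, and $M$ is empty by Proposition \ref{elliptic}.

In the remaining case, the theorem of Borel and de Siebenthal \cite[Theorem 6.96]{Kn} provides a positive system with exactly one noncompact simple root in each noncompact simple factor. The element $\lambda=2\rho_n$ is orthogonal to the compact simple roots, and it is a positive combination of simple roots on each noncompact factor. It is therefore positive on the noncompact simple roots. So $\lambda$ is dominant and strongly elliptic, and it is exceptional with $w=1$.

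Take $M=G\lambda$ and $\CL=G\times_{G_\lambda}\chi_\lambda$. The action is proper and transitive, $\CL$ is positive, and $M_0=\emptyset$. By Lemma \ref{kostant}, the invariant $\CL$-valued $(0,\bullet)$-forms make up a single line. Hence $\dim Q(M,\CL)^G=\pm1$.
\end{proof}

\section{The localized index at a regular value}\label{sec:regular}

The following statement is essentially the local part of the proofs in \cite{TZ,MZ}. We derive it from Lemma \ref{models}, in a form that includes orbifolds.

\begin{proposition}\label{regular}
Suppose that $0$ is a regular value of $\mu$ and that $Z=\mu^{-1}(0)$ is cocompact. Then $\RR(M_0,\CE)$ is the index of the Dolbeault--Dirac operator of the symplectic orbifold $M_0$, twisted by $(\CE|_Z)/G$.
\end{proposition}

\begin{proof}
Deform $J$ so that $\Omega(\cdot,J\cdot)$ is a metric. The action is locally free near $Z$, and there is an orthogonal splitting
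\[
\TT M|_Z=\mathcal H\oplus\g\oplus J\g,
\]
where $\mathcal H$ is the pull-back of $\TT M_0$. Along $Z$, use the inner products on $\g$ induced by $X\mapsto X_M$. The map $(x,X)\mapsto\exp_x(JX_M)$ identifies a neighborhood of the zero section of $Z\times\g$ with a neighborhood of $Z$. By \eqref{moment}, we have $\phi_\g(x,X)=X+O(|X|^2)$. By Proposition \ref{props}(3), we may take $\phi(x,X)=X$.

Choose a metric connection on the orbifold bundle $(Z\times\g)/G\to M_0$. It extends the splitting above to all of $Z\times\g$, with $\g$ tangent to the orbits and $J\g$ tangent to the fibers. By Proposition \ref{props}(2), we may assume that near $Z$ all the data are pulled back from $Z$ by means of this splitting.

For a suitable choice of $f$ and $D$, the operator $D_\tau$ on invariant sections is then $D^h+D^v_\tau$. Here $D^h$ is the horizontal lift of the Dirac operator of $M_0$. The operator $D_\tau^v$ acts along the fibers, on functions with values in $\wedge^\bullet\g_\C$. In orthonormal coordinates $x_j$, and with $\epsilon_j=\epsilon(e_j)$, it is
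\[
\sum_j\bigl(c(Je_j)\partial_j+i\tau x_jc(e_j)\bigr)
=i\sum_j\bigl(\epsilon_j(\partial_j+\tau x_j)+\epsilon_j^*(\partial_j-\tau x_j)\bigr).
\]
This operator is invariant under the orthogonal group, so it anticommutes with $D^h$. Its square is a harmonic oscillator, bounded below by $\tau^2|x|^2-\tau\dim\g$. Thus $D^h+D^v_\tau$ is a model on $Z\times\g$.

The kernel of $D^v_\tau$ is spanned by the invariant Gaussian $e^{-\tau|x|^2/2}$ in degree $0$, and the other eigenvalues of its square are at least $2\tau$. Hence the kernel of the model is the kernel of the Dirac operator of $M_0$, with the same grading.
\end{proof}

\section{List of notations}\label{sec:not}

\begin{itemize}
\item $\fr$, $\fs=\g/\fr$ -- the radical of $\g$ and the semisimple quotient.
\item $\CL$, $\Omega$, $\mu$ -- the positive line bundle, its symplectic form and its moment map.
\item $\phi$, $\kappa$, $D_\tau$ -- an equivariant map $M\to\g$, its vector field and the deformed Dirac operator.
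\item $\Ind(\CE,\phi,Z)$ -- the localized index (Lemma \ref{models}).
\item $e_x(\beta)$ -- the difference of the sums of positive weights of $\beta$ on $\TT_xM$ and on $\g_\C$ (\S\ref{sec:van}).
\item $Z_\fb$, $\phi_\fb$, $\RR_\fb$ -- the zero level, the equivariant map and the index attached to an ideal $\fb$ (Definition \ref{defRR}).
\item $\sgn(\lambda)$, $\chi_\lambda$ -- the sign and the character of an exceptional element (Definition \ref{defexc}).
\item $\fl$, $\fm$, $\fu$, $\fc$, $H$, $Y$ -- the data of the cross-section (\S\ref{sec:general}).
\end{itemize}

\end{document}
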